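\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\Zh}{\widehat{\mb Z}}
\newcommand{\Rh}{\widehat{\mb R}}

\begin{document}
\title{Wirsing's theorem and Elliott's inequalities for any number of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\dots,f_k$ be real additive functions, and let
$$F(n)=f_1(a_1n+b_1)+\cdots+f_k(a_kn+b_k),$$
where no two of the linear forms are proportional. We bound the distance of each $f_j$ from a multiple of the logarithm on $[1,x]$ by the size of $F$ on $[1,x^C]$ and boundedly many initial values of the $f_j$. This is done both in the supremum norm and in mean square, with constants depending only on the forms. It extends inequalities of Wirsing and Elliott from two forms to arbitrarily many. In particular, completely additive functions with $f_0(n)+\cdots+f_k(n+k)=o(\log n)$ are all multiples of $\log n$, and here $o(\log n)$ cannot be replaced by $O(\log n)$.
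\end{abstract}
\maketitle

\section{Introduction and Main Results}

\subsection{Motivation}
Consecutive integers are expected to factor independently of one another. An additive function $f:\mb N\to\mb R$ should therefore have small differences $f(n+1)-f(n)$ only if it is close to $c\log n$. Erd\H os \cite{Erd} showed that $f=c\log$ when the differences tend to zero, and Wirsing \cite{Wir1} showed that $f=c\log+O(1)$ when they are bounded. For completely additive $f$, Wirsing \cite{Wir2} later obtained the much stronger implication
\begin{equation}\label{eq:wirsing}
f(n+1)-f(n)=o(\log n)\quad\Longrightarrow\quad f=c\log .
\end{equation}

\begin{ex}\label{ex:sharp}
Let $f(n)$ be the exponent of $2$ in $n$. Then $f$ is completely additive and $f(n)\ll\log n$, so every fixed linear combination of shifts of $f$ is $O(\log n)$. The order of magnitude in \eqref{eq:wirsing} is thus best possible.
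\end{ex}

We show that the same threshold applies to any number of shifts, each carrying its own function.

\begin{cor}\label{cor:shifts}
Let $k\ge1$, and let $f_0,\dots,f_k:\mb N\to\mb R$ be completely additive. Then
$$f_0(n)+f_1(n+1)+\cdots+f_k(n+k)=o(\log n)$$
if and only if $f_j=c_j\log$ for each $j$, with $c_0+\cdots+c_k=0$.
\end{cor}

\subsection{Sums of additive functions along linear forms}
Throughout the paper we fix $k\geq2$ and integral forms $L_j(n)=a_jn+b_j$, $1\le j\le k$, with
$$a_j\ge1,\qquad b_j\ge0,\qquad (a_j,b_j)=1,\qquad a_ib_j\ne a_jb_i\quad(i\ne j).$$
The condition $b_j\geq 0$ can always be arranged by translating $n$. Given real additive functions $f_1,\dots,f_k$, put
$$F(n):=f_1(L_1(n))+\cdots+f_k(L_k(n)).$$
Only the values of $f_j$ at integers coprime to $a_j$ enter $F$.

\begin{prob}\label{prob}
Estimate the individual functions $f_j$, up to multiples of the logarithm, in terms of $F$.
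\end{prob}

Questions of this kind go back to K\'atai; see \cite{Kat2} for a survey. For two forms, Problem \ref{prob} is the subject of Elliott's monograph \cite{EllBook}. Its main analytic results are a mean square inequality and a supremum inequality for differences $f(an+b)-f(An+B)$, the latter generalising the estimates in \cite{Wir2}. Elliott \cite{EllShift} and K\'atai \cite{Kat1} also treated linear combinations $\sum_j\alpha_jf(n+j)$ of shifts of a single function. To our knowledge, neither inequality was known for three or more forms with unrelated functions $f_j$.

\subsection{The inequalities}
We solve Problem \ref{prob} in both norms, for every $k$. Write
$$\|\mathbf f\|_C:=\max_{1\le j\le k}\ \max_{n\le C}|f_j(n)|.$$

\begin{thm}\label{thm:sup}
There is a constant $C$, depending only on the forms, with the following property. For all real additive functions $f_1,\dots,f_k$ and all $x\ge2$, there are $c_1,\dots,c_k\in\mb R$ such that
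$$\max_{1\le j\le k}\ \max_{\substack{d\le x\\(d,a_j)=1}}|f_j(d)-c_j\log d|\le C\Big(\max_{n\le x^C}|F(n)|+\|\mathbf f\|_C\Big).$$
\end{thm}

\begin{thm}\label{thm:L2}
There is a constant $C$, depending only on the forms, with the following property. For all real additive functions $f_1,\dots,f_k$ and all $x\ge2$, there are $c_1,\dots,c_k\in\mb R$ such that
$$\sum_{j=1}^k\sum_{\substack{p^\ell\le x\\ p\nmid a_j}}\frac{|f_j(p^\ell)-c_j\log p^\ell|^2}{p^\ell}\le C\Big(\max_{1\le y\le x^C}\frac1y\sum_{n\le y}F(n)^2+\|\mathbf f\|_C^2\Big).$$
\end{thm}

\begin{rem}
No growth condition is imposed on the $f_j$, and they may depend on $x$. The term $\|\mathbf f\|_C$ cannot be omitted: the indicator $f$ of the even integers is additive, and $f(n+2)-f(n)$ vanishes identically. One step of the proof uses compactness, so we obtain no numerical value for $C$.
\end{rem}

For fixed functions, Theorem \ref{thm:sup} gives the following. Part (a) contains Corollary \ref{cor:shifts}. Here $\log^*n$ is the number of times the logarithm must be applied to $n$ to reach a value at most $1$.

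\begin{cor}\label{cor:growth}
In each conclusion below, $n\geq 2$ runs through the integers coprime to $a_j$.
\begin{enumerate}[(a)]
\item If the $f_j$ are completely additive and $F(n)=o(\log n)$, then $f_j(n)=c_j\log n$ for constants $c_j$ with $\sum_jc_j=0$.
\item If the $f_j$ are additive and $F(n)\ll(\log 2n)^\beta$, then
$$f_j(n)=\begin{cases}c_j\log n+O((\log n)^\beta)&\text{if }0\le\beta<1,\\ O(\log n\,\log^*n)&\text{if }\beta=1,\\ O((\log n)^\beta)&\text{if }\beta>1.\end{cases}$$
\end{enumerate}
\end{cor}

\section*{Notation and Conventions}
The letter $p$ denotes a prime. Implied constants may depend on the forms $L_j$. We put $a:=a_1\cdots a_k$ and $r_j:=b_j/a_j$, so the $r_j$ are distinct. For a set of primes $\mc B$, we let $\theta_{\mc B}$ be the indicator of the integers having no prime factor in $\mc B$. For a real additive function $g$, set
$$\mc E(g;X):=\sum_{p\le X}\frac{\min\{1,g(p)^2\}}p.$$

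We write $\mb P_X$ and $\mb E_X$ for probability and expectation when $n$ is drawn from $(X/\log X,X]$ with weight proportional to $1/n$. For fixed $h$ and $p$, and uniformly in $S\subseteq\mb N$,
\begin{equation}\label{eq:invariance}
\mb P_X(n+h\in S)=\mb P_X(S)+o(1),\qquad \mb P_X(n\in pS)=\tfrac1p\mb P_X(S)+o(1).
\end{equation}
Finally, $\Zh$ is the ring of profinite integers, and $\Rh=\mb R\cup\{\infty\}$ carries the chordal metric.

\section{Proof Ideas}

\subsection{Typical primes}
Suppose that $|F|\le1$. We first show that each $f_j(p)$ is close to $c_j\log p$ for most $p\le X$ (Proposition \ref{prop:typical}).

For two forms one can pass to the bounded multiplicative functions $e^{iuf_j}$, apply Tao's theorem on binary correlations, and compare the results for different $u$. This is the projection method of Mangerel \cite[Sec.~3]{Man1}, \cite[Sec.~4]{Man2}, and we give the version we need in Section \ref{sec:proj}. With $k$ forms it would lead to correlations of order $k$.

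We avoid these by means of an elementary fact: real random variables that are \emph{pairwise} independent and have constant sum are themselves constant. If the desired estimate fails, we rescale the $f_j$ and pass to a stationary limit process. Additivity yields one linear relation for this process for each prime $p\equiv1\pmod a$, valid for most $n$ divisible by $p$. Tao's entropy decrement argument removes the condition $p\mid n$. After averaging over $p$, the terms of the relation become pairwise independent, conditionally on the rational Kronecker factor. This forces the process to be periodic, which is incompatible with the rescaling. The combination of limit processes with entropy decrement and averages over primes is due to Frantzikinakis and Host \cite{FH}.

The rescaled functions may still be enormous on a sparse set of primes, so the limit process is allowed to take the value $\infty$. A theorem of Ter\"av\"ainen shows that such values cannot cluster.

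\subsection{All integers}
To estimate a single value $f_j(d)$, we look for $n$ with $d\mid L_j(n)$ such that every other contribution to $F(n)$ is typical. The difficulty is that the other $L_i(n)$ then lie in fixed classes modulo $d$, which might consist entirely of atypical integers.

We therefore require each of these $L_i(n)$ to have a prime factor $p$ of size a small power of $X$. This costs only a constant factor in the number of admissible $n$. As $p$ varies, the cofactor $L_i(n)/p$ spreads over the classes modulo $d$, and so it is usually typical (Proposition \ref{prop:all}).

\section{Background and auxiliary results}

\subsection{Correlations of multiplicative functions}
For multiplicative functions $G,H$ bounded by $1$, let
$$\mb D(G,H;X)^2:=\sum_{p\le X}\frac{1-\operatorname{Re}G(p)\overline{H(p)}}p.$$
This distance satisfies the triangle inequality, as well as
$$\mb D(G_1G_2,H_1H_2;X)\le\mb D(G_1,H_1;X)+\mb D(G_2,H_2;X);$$
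see \cite{GS}. We also use the following standard consequence of the Vinogradov--Korobov estimates:
\begin{equation}\label{eq:nit}
\text{for }|t|\le X^2,\qquad \mb D(1,n^{it};X)=O(1)\iff t=O(1/\log X).
\end{equation}

\begin{thm}[Tao {\cite[Thm.~1.3]{Tao}}]\label{thm:tao}
Let $L,L'$ be non-proportional integral linear forms with positive leading coefficients, and let $\e>0$. There is an integer $A$ such that the following holds for all large $X$. If $G,G'$ are multiplicative, bounded by $1$, and
$$|\mb E_X\,G(L(n))G'(L'(n))|\ge\e,$$
then $\mb D(G,\chi(n)n^{it};X)^2\le A$ for some character $\chi$ of modulus at most $A$ and some $|t|\le AX$.
\end{thm}

\begin{thm}[Ter\"av\"ainen {\cite[Thm.~1.4]{Ter}}]\label{thm:ter}
Let $X\to\infty$ along a sequence, and let $G,G':\mb N\to[-1,1]$ be multiplicative functions that may depend on $X$. Write $M(G):=X^{-1}\sum_{X\le n\le2X}G(n)$. Suppose that for every fixed residue class $r\pmod q$,
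$$\frac1X\sum_{\substack{X\le n\le2X\\ n\equiv r\ (q)}}G(n)=\frac{M(G)}q+o(1).$$
Then $\mb E_X\,G(n)G'(n+h)=M(G)M(G')+o(1)$ for every fixed $h\ne0$.
\end{thm}

\subsection{Sifting by a sparse set of primes}
\begin{lem}\label{lem:sieve}
Fix $B>0$. Let $\mc B$ be a set of primes with $\sum_{p\in\mc B}1/p\le B$, and put $\theta=\theta_{\mc B}$ and $\rho(y)=y^{-1}\sum_{n\le y}\theta(n)$.
\begin{enumerate}[(a)]
\item We have $\rho(y)\gg_B1$ for $y\ge1$.
\item Fix $q$. As $y\to\infty$,
$$\sum_{\substack{n\le y'\\ n\equiv r\ (q)}}\theta(n)=\Big(\frac{\rho(y)}q+o(1)\Big)y',$$
uniformly in $r$, in $y'\in[y,2y]$, and in sets $\mc B$ containing no prime factor of $q$.
\item If $\mc B$ depends on $X$ and $\min\mc B\to\infty$ as $X\to\infty$, then for fixed $h\ne0$,
$$\mb E_X(\theta(n)-\rho(X))(\theta(n+h)-\rho(X))=o(1).$$
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the theorem of Erd\H os and Ruzsa \cite{ER}.

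For (b), let $e$ run over products of at most $s$ distinct primes from $\mc B$. By the Bonferroni inequalities, the sum equals
$$\frac{y'}q\sum_{e\le2y}\frac{\mu(e)}e+O\Big(\sum_{e\le2y}1\Big)+O\Big(\frac{yB^{s+1}}{(s+1)!}\Big).$$
For fixed $s$ the first error term is $o(y)$. Compare this with the case $q=1$, $y'=y$, and then let $s\to\infty$.

By (b), the function $\theta$ satisfies the hypothesis of Theorem \ref{thm:ter}, and $M(\theta)=\rho(X)+o(1)$. Taking $G=\theta$ and $G'\in\{\theta,1\}$ gives (c).
\end{proof}

\subsection{Two probabilistic lemmas}
Let $\mc P_s$ be the set of primes $p\equiv1\pmod a$ in $(2^s,2^{s+1}]$. The first lemma is a form of the entropy decrement argument of \cite{Tao}.

\begin{lem}\label{lem:entropy}
Let $T$ be an invertible measure-preserving map of a probability space $(\Omega,\mu)$, and let $\nu:\Omega\to\Zh$ satisfy $\nu\circ T=\nu+1$. Let $\pi$ be a measurable function with finitely many values, and let $D\in\mb N$. For each $p$, let $E_p$ be an event determined by $(\pi\circ T^i)_{|i|\le Dp}$. Then
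$$\liminf_{s\to\infty}\Big|\frac1{|\mc P_s|}\sum_{p\in\mc P_s}\big(p\,\mu(E_p\cap\{p\mid\nu\})-\mu(E_p)\big)\Big|=0.$$
\end{lem}

\begin{proof}
The law of $\nu$ is Haar measure. Put $N_s=(2D+1)2^{s+1}$, and let $\Pi_s$ be the block of the $N_s$ symbols $\pi\circ T^i$ with $-D2^{s+1}<i\le(D+1)2^{s+1}$. Let $\nu_s=(\nu\bmod p)_{p\in\mc P_s}$; its entropy is $H(\nu_s)\ll2^s$. Set $h_s=H(\Pi_s)/N_s$, and let $I_s$ be the mutual information of $\Pi_s$ and $\nu_s$.

For $t=s+\lceil2\log_2s\rceil$, the block $\Pi_t$ consists of $2^{t-s}$ translates of $\Pi_s$. Each of them has conditional entropy $H(\Pi_s)-I_s$ given $\nu_s$. Hence
$$h_t\le h_s-I_s/N_s+O(s^{-2}).$$
The iterates $s_i$ of the map $s\mapsto t$ satisfy $s_i\ll i\log i$, so $\sum1/s_i$ diverges. Since $h_s\ge0$, there must be a sequence of $s$ along which $I_s=o(2^s/s)=o(|\mc P_s|)$.

Now let $\Phi=\sum_{p\in\mc P_s}\Phi_p$, where
$$\Phi_p:=2^{-s-1}\sum_{1\le i\le2^{s+1}}(p1_{p\mid\nu+i}-1)\,1_{E_p}\circ T^i.$$
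This is a function of $(\Pi_s,\nu_s)$, and its expectation is the sum in the statement. If $\Pi_s$ is frozen and $\nu_s$ is replaced by a uniform variable, the $\Phi_p$ are independent, have mean zero, and are bounded by $2$. The variational inequality for relative entropy and Hoeffding's lemma therefore give
$$u\,\mb E\Phi\le I_s+2u^2|\mc P_s|\qquad(u\in\mb R).$$
Thus $|\mb E\Phi|\ll(I_s|\mc P_s|)^{1/2}$, which proves the lemma.
\end{proof}

Let $\mc C\subset\Rh^{k+1}$ consist of the real solutions $(z_1,\dots,z_k,\lambda)$ of $z_1+\cdots+z_k=\lambda$, together with all points having at least two infinite coordinates. This set is closed.

\begin{lem}\label{lem:pairwise}
Let $Z_1,\dots,Z_k$ be pairwise independent random variables in $\Rh$ with $\sum_j\mb P(Z_j=\infty)<1$. Suppose that for some $\lambda\in\mb R$ we have $(Z_1,\dots,Z_k,\lambda)\in\mc C$ almost surely. Then each $Z_j$ is almost surely a real constant.
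\end{lem}

\begin{proof}
Choose $t\ge|\lambda|$ such that $\gamma:=\sum_i\mb P(|Z_i|>t)<1$. If $|Z_j|>kt$, then $|Z_i|>t$ for some $i\ne j$. By pairwise independence,
$$\mb P(|Z_j|>kt)\le\gamma\,\mb P(|Z_j|>kt).$$
So all the $Z_j$ are bounded, and $\sum_j\operatorname{Var}Z_j=\operatorname{Var}\sum_jZ_j=0$.
\end{proof}

\section{The projection method for a single function}\label{sec:proj}

\begin{prop}\label{prop:proj}
Fix $Q\in\mb N$, and let $L$ be one of the forms $L_j$. There is $B\geq 1$ such that the following holds for all large $X$. If $f$ is real and additive, and
$$\mb P_X\big(|f(L(n+Q))-f(L(n))|\le1\big)\ge\tfrac34,$$
then $\mc E(f-c\log;X)\le B$ for some $c\in\mb R$.
\end{prop}

\begin{proof}
For $|u|\le1/2$,
$$\operatorname{Re}\mb E_X\,e^{iuf(L(n+Q))}e^{-iuf(L(n))}\ge\tfrac34\cos\tfrac12-\tfrac14>\tfrac13.$$
By Theorem \ref{thm:tao}, we have $\mb D(e^{iuf},\chi_u(n)n^{it_u};X)\ll1$, where $\chi_u$ has modulus at most $A$ and $|t_u|\le AX$. We may assume that $A\ge3$. Raising to the power $A!$ makes every $\chi_u$ principal. So for each $u\in[0,2]$ there is $\tau(u)=O(X)$ such that
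$$\mb D(e^{iuf},n^{i\tau(u)};X)\ll1.$$
The triangle inequalities and \eqref{eq:nit} now give
$$\tau(u+v)-\tau(u)-\tau(v)\ll1/\log X\qquad(u,v\in[0,1]).$$

Put $c=\tau(1)$ and $\eta(u)=\tau(u)-cu$. Then $\eta$ is bounded, $\eta(1)=0$, and
$$2\eta(u)=\eta(\{2u\})+O(1/\log X)\qquad(0\le u<1).$$
Taking suprema shows that $\eta\ll1/\log X$ on $[0,1]$. With $g=f-c\log$, it follows that
$$\sum_{p\le X}\frac{1-\cos(ug(p))}p\ll1\qquad(0\le u\le1).$$
Integrate over $u$ and use $1-(\sin t)/t\gg\min\{1,t^2\}$.
\end{proof}

\section{The values at typical primes}

\begin{prop}\label{prop:typical}
For every $\delta\in(0,1)$ there is $C_1$ with the following property. Suppose that $X\ge C_1$, $K>0$,
$$\|\mathbf f\|_{C_1}\le K\qquad\text{and}\qquad \mb P_X(|F(n)|>K)\le1/C_1.$$
Then there are $c_1,\dots,c_k\in\mb R$ such that
$$\mc E\Big(\frac{f_j-c_j\log}{C_1K};X\Big)\le\delta\qquad(1\le j\le k).$$
\end{prop}

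\begin{proof}
Suppose not. For each $m\in\mb N$, choose a counterexample to the assertion with $C_1=m$, scaled so that $K=1$. Thus $X\ge m$,
\begin{equation}\label{eq:hyp}
\|\mathbf f\|_m\le1\qquad\text{and}\qquad\mb P_X(|F(n)|>1)\le1/m.
\end{equation}
We suppress the dependence on $m$, let $m\to\infty$, and pass to subsequences freely. Fix
$$w:=a\,k!,\qquad Q:=\prod_{i<j}w|r_i-r_j|\in\mb N,\qquad \delta':=\tfrac12\min\{\delta,1/k\}.$$

\medskip\noindent\underline{Step 1: Choosing the scale.}
Let $\sigma$ be the least number $\ge1$ such that
\begin{equation}\label{eq:sigma}
\mb P_X\big(|f_j(L_j(n+Q))-f_j(L_j(n))|\le\sigma\big)\ge\tfrac34\qquad(1\le j\le k).
\end{equation}
By Proposition \ref{prop:proj}, there are $c_j$ for which $g_j:=f_j-c_j\log$ satisfies $\mc E(g_j/\sigma;X)\le B$. Let $V$ be the least number $\ge\sigma$ such that
\begin{equation}\label{eq:V}
\sum_{\substack{p\le X\\|g_j(p)|>V}}\frac1p\le\delta'\qquad(1\le j\le k).
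\end{equation}
For $t\ge1$ we have $\mc E(g_j/(tV);X)\le\delta'+B/t^2$. Since we started with a counterexample, $V>m\sqrt{\delta/(2B)}$. Hence $V\to\infty$.

Next we check that $c_j=o(\sigma)$. If $|c_j|\ge\e\sigma$ for a fixed $\e>0$, then \eqref{eq:hyp} gives $|g_j(p)|\ge\sigma$ for all $p\in(e^{2/\e},m]$. For large $m$ this contradicts $\mc E(g_j/\sigma;X)\le B$. Consequently, for each fixed $n$,
\begin{equation}\label{eq:small}
|g_j(n)|\le1+o(\sigma)=o(V).
\end{equation}

Define
$$\mc A_j:=\{p\le X:|g_j(p)|>2\sigma\},\qquad \mc B_j:=\{p\le X:|g_j(p)|>V\}.$$
These sets have reciprocal sums at most $B$ and $\delta'$ respectively. By \eqref{eq:small}, their least elements tend to infinity. Put
$$M_j:=\sum_{\substack{p\le X\\p\notin\mc A_j}}\frac{g_j(p)}p,\qquad y_j(n):=\frac{g_j(L_j(n))-M_j}V,$$
$$\lambda(n):=-\frac1V\sum_j\big(M_j+c_j\log(a_jn)\big).$$

We claim that
\begin{equation}\label{eq:decomp}
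y_j(n)=\frac1V\sum_{\substack{p\mid L_j(n)\\p\in\mc A_j}}g_j(p)+\frac\sigma VR_j(n)+o_{\mb P}(1),\qquad \mb E_XR_j^2\ll_B1,
\end{equation}
where $o_{\mb P}(1)$ tends to zero in probability. The term $R_j$ is the centred contribution of the primes $p\leq X$ outside $\mc A_j$, divided by $\sigma$. Its bound follows from the Tur\'an--Kubilius inequality on dyadic intervals, since the primes in $(X/\log X,X]$ have reciprocal sum $o(1)$. The probability that $L_j(n)$ has a prime factor exceeding $X$ is $o(1)$. For fixed $t$, prime powers $p^\ell\le t$ with $\ell\ge2$ contribute $o(1)$ by \eqref{eq:small}, and larger ones occur with probability $O(t^{-1/2})$. This proves \eqref{eq:decomp}.

Finally, for fixed integers $s_1,\dots,s_k$,
\begin{equation}\label{eq:sum}
\sum_jy_j(n+s_j)=\lambda(n)+\frac1V\sum_jf_j(L_j(n+s_j))+o(1).
\end{equation}

\medskip\noindent\underline{Step 2: The limit process.}
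Consider the vector
$$\xi(n):=\Big(\big(y_j(n),\,\theta_{\mc A_j}(L_j(n)),\,\theta_{\mc B_j}(L_j(n))\big)_{j\le k},\ \lambda(n)\Big)$$
in the compact space $\mc X=(\Rh\times\{0,1\}^2)^k\times\Rh$. Along a subsequence, the law of $((\xi(n+i))_{i\in\mb Z},n)$ under $\mb P_X$ converges to a measure $\mu$ on $\Omega=\mc X^{\mb Z}\times\Zh$. By \eqref{eq:invariance}, this measure is invariant under the map $T$ induced by $n\mapsto n+1$.

Denote the coordinates at time $0$ by $Y_j,\alpha_j,\beta_j,\Lambda$, and the profinite coordinate by $\nu$. We write $TU$ for $U\circ T$. Clearly $T\Lambda=\Lambda$. Let $\mc K$ be the $\sigma$-algebra generated by the $T^q$-invariant sets, as $q$ ranges over $\mb N$.

By Lemma \ref{lem:sieve}(c), for $\theta=\theta_{\mc A_j}$ or $\theta_{\mc B_j}$ and fixed $q,H$,
$$\mb E_X\Big|\frac1H\sum_{h\le H}\theta(n+a_jqh)-\rho(X)\Big|^2\le\frac1H+o(1).$$
Restricting $n$ to the values of $L_j$ costs a factor $O(1)$. The mean ergodic theorem, followed by martingale convergence along $q=1!,2!,\dots$, shows that the following conditional expectations are constant:
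\begin{equation}\label{eq:even}
\mb E(\alpha_j\mid\mc K)=\rho_j>0,\qquad \mb E(\beta_j\mid\mc K)=\rho_j'\ge1-\delta'.
\end{equation}
The positivity of $\rho_j$ is Lemma \ref{lem:sieve}(a).

When $L_j(n)$ has no prime factor in $\mc B_j$, the first term in \eqref{eq:decomp} is bounded by the number of prime factors of $L_j(n)$ in $\mc A_j$. That number has bounded mean. Thus $Y_j$ is finite almost everywhere on $\{\beta_j=1\}$, and
\begin{equation}\label{eq:overflow}
\mu(Y_j=\infty\mid\mc K)\le\delta'.
\end{equation}

By \eqref{eq:hyp} and \eqref{eq:sum}, we have $(Y_1,\dots,Y_k,\Lambda)\in\mc C$ almost surely. Hence $\Lambda$ is finite whenever all the $Y_j$ are. The latter event has conditional probability at least $1/2$ given $\mc K$, and $\Lambda$ is $\mc K$-measurable. It follows that $\Lambda$ is finite almost surely.

\medskip\noindent\underline{Step 3: A relation for each prime.}
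For $p\equiv1\pmod a$, put
$$Z^{(p)}:=\big(T^{(p-1)r_1}Y_1,\dots,T^{(p-1)r_k}Y_k\big).$$
If $n=pn'$, then $L_j(n+(p-1)r_j)=pL_j(n')$. Provided that $p$ divides none of the $L_j(n')$, we get
$$\sum_jf_j\big(L_j(n+(p-1)r_j)\big)=F(n')+\sum_jf_j(p).$$
The proviso excludes at most $k$ classes modulo $p^2$. Since $V\to\infty$, equations \eqref{eq:invariance}, \eqref{eq:hyp} and \eqref{eq:sum} yield
\begin{equation}\label{eq:relp}
\mu\big((Z^{(p)},\Lambda)\notin\mc C,\ p\mid\nu\big)\le k/p^2.
\end{equation}

Partition $\Rh$ into finitely many Borel sets of diameter at most $\e$. Let $E_p$ be the event that the product cell containing $(Z^{(p)},\Lambda)$ is disjoint from $\mc C$. By \eqref{eq:relp} and Lemma \ref{lem:entropy}, the average of $\mu(E_p)$ over $p\in\mc P_s$ is at most $\e$ for arbitrarily large $s$. Outside $E_p$, the point $(Z^{(p)},\Lambda)$ is within $\e$ of $\mc C$ in the maximum metric. Letting $\e\to0$, we obtain a sequence of $s\to\infty$ along which
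\begin{equation}\label{eq:dist}
\frac1{|\mc P_s|}\sum_{p\in\mc P_s}\int\operatorname{dist}\big((Z^{(p)},\Lambda),\mc C\big)\,d\mu\longrightarrow0.
\end{equation}

\medskip\noindent\underline{Step 4: Each $Y_j$ is finite and $\mc K$-measurable.}
If $U\in L^2(\mc K)$, then $h\mapsto T^hU$ is uniformly continuous for the profinite topology on $\mb Z$. It therefore extends continuously to $h\in\Zh$. The same holds for every real $\mc K$-measurable $U$, with convergence in measure in place of $L^2$ convergence.

Choose $\omega\in\Omega$ according to $\mu$ and, independently, choose $p\in\mc P_s$ uniformly. Along a subsequence of the $s$ in \eqref{eq:dist}, the triple $(\omega,p,Z^{(p)}(\omega))$ converges in law on $\Omega\times\Zh\times\Rh^k$. Call the limit $(\omega,v,Z)$. By the prime number theorem in progressions, $v$ is Haar distributed on
$$\mc U:=\{v\in\Zh^\times:v\equiv1\ (\mathrm{mod}\ a)\},$$
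and it is independent of $\omega$. By \eqref{eq:dist}, we have $(Z,\Lambda)\in\mc C$ almost surely.

Let $\mc G$ be the $\sigma$-algebra generated by $\mc K$ and $v$. We claim that for $i\ne j$ and continuous $\varphi,\psi:\Rh\to\mb R$,
\begin{equation}\label{eq:indep}
\mb E\big(\varphi(Z_i)\psi(Z_j)\mid\mc G\big)=T^{(v-1)r_i}\mb E(\varphi(Y_i)\mid\mc K)\cdot T^{(v-1)r_j}\mb E(\psi(Y_j)\mid\mc K).
\end{equation}
It suffices to test against $\Psi(\omega)1_{v\equiv b\ (aq)}$, where $\Psi$ is bounded and $T^q$-invariant. The left side of \eqref{eq:indep} then gives the limit of
\begin{equation}\label{eq:test}
\frac1{|\mc P_s|}\sum_{\substack{p\in\mc P_s\\p\equiv b\ (aq)}}\int\Psi\cdot T^{(p-1)r_i}\varphi(Y_i)\cdot T^{(p-1)r_j}\psi(Y_j)\,d\mu.
\end{equation}
Here $\Psi$ need not be continuous, because the law of $\omega$ does not depend on $s$.

Apply $T^{-(p-1)r_i}$ to the integrand. The first two factors become independent of $p$. The function $U=\psi(Y_j)-\mb E(\psi(Y_j)\mid\mc K)$ has a spectral measure with no mass on the rationals. By Vinogradov's theorem, irrational multiples of the primes in a reduced residue class are equidistributed modulo $1$. Since $r_i\ne r_j$, the spectral theorem and dominated convergence give
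$$\frac1{|\mc P_s|}\sum_{\substack{p\in\mc P_s\\p\equiv b\ (aq)}}T^{(p-1)(r_j-r_i)}U\longrightarrow0\qquad\text{in }L^2.$$
We may thus replace $\psi(Y_j)$ in \eqref{eq:test} by its conditional expectation. All factors other than the one involving $\varphi(Y_i)$ are then $\mc K$-measurable, so we may replace $\varphi(Y_i)$ as well. The resulting integral is a continuous function of $p\in\mc U$, and \eqref{eq:indep} follows.

By \eqref{eq:indep}, the $Z_j$ are pairwise independent conditionally on $\mc G$. Take $\varphi=1$ and let $\psi$ decrease to the indicator of $\infty$. Together with \eqref{eq:overflow}, this gives $\mb P(Z_j=\infty\mid\mc G)\le\delta'$. Since $\Lambda$ is finite and $\mc G$-measurable, Lemma \ref{lem:pairwise} applies to almost every conditional law. So $Z_j$ is finite and $\mc G$-measurable.

The variables $Z_j$ and $Y_j$ have the same law. Hence $Y_j$ is finite, and \eqref{eq:indep} gives
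$$\int\psi(Y_j)^2\,d\mu=\mb E\big(\mb E(\psi(Z_j)\mid\mc G)^2\big)=\int\mb E(\psi(Y_j)\mid\mc K)^2\,d\mu$$
for every $\psi$. Thus $Y_j$ is $\mc K$-measurable.

\medskip\noindent\underline{Step 5: Periodicity.}
By \eqref{eq:dist}, continuity in $v$, and the full support of Haar measure,
$$\sum_jT^{(v-1)r_j}Y_j=\Lambda\qquad\text{for every }v\in\mc U.$$
Choose $v$ such that $v+iw\in\mc U$ for $0\le i<k$. This is possible: at primes dividing $w$ take the component $1$, and at any other prime $p>k$ avoid $k$ residue classes. With $U_j=T^{wr_j}$ and $Y_j'=T^{(v-1)r_j}Y_j$, we obtain
$$\sum_jU_j^iY_j'=\Lambda\qquad(0\le i<k).$$
Combine these equations using the coefficients of the polynomial $\prod_{l\ne j}(z-U_l)$. The result is
$$\prod_{l\ne j}(U_j-U_l)\,Y_j'=\prod_{l\ne j}(1-U_l)\,\Lambda=0.$$
Each $w(r_j-r_l)$ divides $Q$, so $(T^Q-1)^{k-1}Y_j=0$. Almost surely, then, $h\mapsto Y_j(T^{Qh}\omega)$ is a polynomial. A non-constant polynomial tends to infinity, whereas the law of $T^{Qh}Y_j$ does not depend on $h$. Therefore
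\begin{equation}\label{eq:periodic}
T^QY_j=Y_j\qquad(1\le j\le k).
\end{equation}

\medskip\noindent\underline{Step 6: The contradiction.}
We may assume that $\sigma/V$ converges.

Suppose first that the limit is positive, so that $\sigma\to\infty$. By \eqref{eq:periodic} and the finiteness of $Y_j$,
$$\frac{f_j(L_j(n+Q))-f_j(L_j(n))}V=y_j(n+Q)-y_j(n)+o(1)=o_{\mb P}(1).$$
For large $m$, condition \eqref{eq:sigma} then holds with $\sigma/2\ge1$ in place of $\sigma$. This contradicts the minimality of $\sigma$.

Suppose instead that $\sigma=o(V)$. By \eqref{eq:decomp}, $Y_j$ vanishes almost everywhere on $\{\alpha_j=1\}$. Since $Y_j$ is $\mc K$-measurable, \eqref{eq:even} implies that $Y_j=0$ almost surely, for every $j$.

On the other hand, the minimality of $V$ provides an index $j$ for which the primes $p\le X$ with $|g_j(p)|>V/2$ have reciprocal sum exceeding $\delta'$. For a small fixed $\eta>0$, those with $p\le X^{1-\eta}$ have reciprocal sum at least $\delta'/2$. They all lie in $\mc A_j$ when $m$ is large. For each such $p$, consider the event
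$$L_j(n)=pe\quad\text{with}\quad\theta_{\mc A_j}(e)=1.$$
By Lemma \ref{lem:sieve}(a) and (b), applied on dyadic intervals, it has probability $\gg_B1/p$. These events are disjoint, so their union has probability bounded away from zero. On that union \eqref{eq:decomp} gives $|y_j(n)|\ge1/2+o_{\mb P}(1)$. This contradicts $Y_j=0$, and completes the proof.
\end{proof}

\section{From typical primes to all integers}

For an additive function $g$, let $g^*(p)=g(p)$ if $|g(p)|\le1$ and $g^*(p)=0$ otherwise. Put
$$M_g(d):=\sum_{\substack{p\le X\\p\nmid d}}\frac{g^*(p)}p.$$
We call $g$ \emph{$(\delta,X)$-small} if $\mc E(g;X)\le\delta$ and $|g(n)|\le1$ for all $n\le\delta^{-2}$.

\begin{lem}\label{lem:typ}
Let $0<\delta\le1/10$, let $X$ be large in terms of $\delta$, and let $g$ be $(\delta,X)$-small. Suppose that $d\le X^\delta$ and $X^{1/2}\le y\le X^{1+\delta}$. Then all but $O(\delta y\phi(d)/d)$ of the integers $m\le y$ coprime to $d$ satisfy
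\begin{equation}\label{eq:typ}
g(m)=M_g(d)+O(\delta^{-2})\qquad\text{and}\qquad|g(p^\ell)|\le1\ \text{ whenever }p^\ell\,\|\,m.
\end{equation}
The implied constants are absolute.
\end{lem}

\begin{proof}
Put $N=y\phi(d)/d$, and consider only integers $m\le y$ coprime to $d$. For $(e,d)=1$, the number of these divisible by $e$ is $N/e+O(\phi(d))$. This is $O(N/e)$ when $e\le y/d$. We discard four sets.

The $m$ with a prime factor exceeding $y/X^\delta$ number at most
$$\sum_{\substack{e\le X^\delta\\(e,d)=1}}\pi(y/e)\ll\frac y{\log X}\prod_{\substack{p\le X^\delta\\p\nmid d}}\Big(1-\frac1p\Big)^{-1}\ll\delta N.$$
The $m$ divisible by a prime $p\le y/X^\delta$ with $|g(p)|>1$ number $O(\delta N)$. The $m$ divisible by some $p^\ell>\delta^{-2}$ with $\ell\ge2$ number $O(\delta N+\sqrt{yd})=O(\delta N)$. Finally, expanding the square gives
$$\sum_m\Big|\sum_{\substack{p\le X^{1/10}\\p\nmid d}}g^*(p)\Big(1_{p\mid m}-\frac1p\Big)\Big|^2\le\delta N+O(dX^{1/5})\ll\delta N.$$
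So the inner sum exceeds $1$ in absolute value for only $O(\delta N)$ values of $m$.

Every remaining $m$ satisfies the second condition in \eqref{eq:typ}. It has at most $11$ prime factors above $X^{1/10}$, and its higher prime powers contribute $O(\delta^{-2})$. The primes above $X^{1/10}$ contribute $O(1)$ to $M_g(d)$, so the first condition holds too.
\end{proof}

\begin{prop}\label{prop:all}
There are $\delta\in(0,1/10]$ and $X_0$, depending only on the forms, with the following property. Let $X\ge X_0$, and let $g_1,\dots,g_k$ be $(\delta,X)$-small. For every $j$ and every $d\le X^\delta$ coprime to $a_j$, there is a set $\mc N(j,d)$ of $\gg X\phi(d)/d^2$ integers $n\in(X/2,X]$ such that:
\begin{enumerate}[(i)]
\item $L_j(n)=dm$ with $(m,d)=1$, and $|g_j(p^\ell)|\le1$ whenever $p^\ell\,\|\,m$;
\item $\displaystyle\sum_ig_i(L_i(n))=g_j(d)+\sum_iM_{g_i}(d)+O(1)$.
\end{enumerate}
\end{prop}

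\begin{proof}
Until $\delta$ is fixed at the end, implied constants do not depend on it. Let $R=\prod_{i<l}|a_ib_l-a_lb_i|$, and let $d_1$ be the largest divisor of $d$ coprime to $R$. Then
$$\phi(d_1)/d_1\asymp\phi(d)/d,\qquad M_{g_i}(d_1)=M_{g_i}(d)+O(1).$$
Call an integer coprime to $d_1$ \emph{typical for $g_i$} if it satisfies \eqref{eq:typ} with $(g_i,d_1)$ in place of $(g,d)$.

Put $z=X^{1/(2k+2)}$ and $N=X\phi(d)/d^2$. We take $\delta$ small enough that $d^4\le z$. Let $\mc N_0$ be the set of $n\in(X/2,X]$ for which $L_j(n)=dm$ with $(m,d)=1$. It is cut out by $\phi(d)$ classes modulo $d^2$. Let $\mc N_1$ consist of those $n\in\mc N_0$ for which every $L_i(n)$ with $i\ne j$ has a prime factor in $(z,z^2]$.

For distinct primes $p_i\in(z,z^2]$, $i\ne j$, the Chinese remainder theorem gives $\asymp N/\prod_ip_i$ elements $n\in\mc N_0$ with $p_i\mid L_i(n)$ for all $i\ne j$. Summing over the primes gives a total $\asymp N$, and each $n$ is counted $O(1)$ times. Hence $|\mc N_1|\gg N$.

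By Lemma \ref{lem:typ}, the integer $L_j(n)/d$ is atypical for $g_j$ for only $O(\delta N)$ values of $n\in\mc N_0$.

Now fix $i\ne j$, and consider factorisations
$$L_i(n)=pt,\qquad n\in\mc N_0,\quad z<p\le z^2.$$
Those with $|g_i(p)|>1$ number $O(\delta N)$, and those with $p\mid t$ number $O(N/z)$. It remains to count those in which $t$ is atypical for $g_i$.

Since $(L_i(n),L_j(n))$ divides $R$, we have $(t,d_1)=1$ and $(t,d^2)\le R^2$. Suppose that $P<p\le2P$, where $z\le P\le z^2$. Then $t\ll X/P$, and Lemma \ref{lem:typ} leaves
$$\ll\delta\,\frac XP\,\frac{\phi(d)}d$$
atypical values of $t$. The integer $pt=L_i(n)$ lies in one of at most $\phi(d)$ classes modulo $d^2$. So, once $t$ is given, $p$ lies in one of at most $R^2\phi(d)$ classes modulo $d^2$. By the Brun--Titchmarsh inequality, the number of such $p$ is
$$\ll\phi(d)\,\frac P{\phi(d^2)\log z}=\frac P{d\log z}.$$
The pair $(p,t)$ determines $n$. Summing over the $O(\log z)$ dyadic values of $P$ gives $O(\delta N)$ factorisations.

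Fix $\delta$ so small that all these exceptions involve at most half of $\mc N_1$, and let $\mc N(j,d)$ be the rest. For $n$ in this set, $L_j(n)/d$ is typical for $g_j$, which gives (i). For $i\ne j$ we have
$$g_i(L_i(n))=g_i(p)+g_i(t)=M_{g_i}(d)+O(1),$$
and (ii) follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:sup} and \ref{thm:L2}}

The two proofs begin in the same way. Let $\delta$ be as in Proposition \ref{prop:all}, and let $C_1$ be the corresponding constant from Proposition \ref{prop:typical}. Take $C$ large and put $X=x^C$, so that $x\le X^\delta$. Let $K>0$ be any number such that
\begin{equation}\label{eq:K}
\|\mathbf f\|_C\le K\qquad\text{and}\qquad\frac1y\sum_{n\le y}F(n)^2\le K^2\quad(1\le y\le X).
\end{equation}
Implied constants in this section do not depend on $C$.

Dyadic decomposition gives $\mb E_XF^2\ll K^2$. By Chebyshev's inequality, Proposition \ref{prop:typical} applies with a constant multiple of $K$. The term $p=2$ in its conclusion shows that $c_j\ll K$. There is therefore $K'\asymp K$ such that all the functions
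$$g_j:=(f_j-c_j\log)/K'$$
are $(\delta,X)$-small.

Since $\log L_i(n)=\log X+O(1)$ on $(X/2,X]$, Proposition \ref{prop:all}(ii) yields
\begin{equation}\label{eq:key}
\frac{F(n)}{K'}=g_j(d)-\sum_i\sum_{p\mid d}\frac{g_i^*(p)}p+\Gamma+O(1)\qquad(n\in\mc N(j,d)),
\end{equation}
where $\Gamma:=\sum_i(M_{g_i}(1)+c_i(\log X)/K')$ does not depend on $j$ or $d$. The set $\mc N(j,1)$ has $\gg X$ elements, so by \eqref{eq:K} it contains an $n$ with $F(n)\ll K$. Taking $d=1$ in \eqref{eq:key}, we find that $\Gamma=O(1)$.

\begin{proof}[Proof of Theorem \ref{thm:sup}]
Take $K=\max_{n\le X}|F(n)|+\|\mathbf f\|_C$. If this vanishes, use an arbitrary $K>0$ and let $K\to0$ at the end; this is permissible because $c_j\ll K$.

Let $S$ be the maximum of $|g_j(d)|$ over all $j$ and all $d\le x$ coprime to $a_j$. For any $d\le x$, we may group the primes dividing $d$ according to the sign of $g_i(p)$. This shows that
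$$\sum_{\substack{p\mid d\\p\nmid a_i}}|g_i(p)|\le2S.$$
Hence the primes $p>4k+a$ contribute at most $S/2$ to the double sum in \eqref{eq:key}, and the remaining primes contribute $O(1)$. Since $|F(n)|\le K$, we get $S\le S/2+O(1)$. Thus $S\ll1$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Let $K^2$ be the expression in brackets in the theorem, with the same convention if it vanishes. If $d\le x$ is a prime power coprime to $a_j$, then $|\mc N(j,d)|\gg X/d$, and \eqref{eq:key} gives
$$g_j(d)^2\ll1+F(n)^2/K^2\qquad(n\in\mc N(j,d)).$$
Suppose that $|g_j(d)|>1$ and $n\in\mc N(j,d)$. By Proposition \ref{prop:all}(i), $d$ is then the only prime power exactly dividing $L_j(n)$ at which $|g_j|>1$. For fixed $j$, the sets $\mc N(j,d)$ belonging to such $d$ are therefore disjoint, and
$$\sum_{\substack{p^\ell\le x,\ p\nmid a_j\\|g_j(p^\ell)|>1}}\frac{g_j(p^\ell)^2}{p^\ell}\ll\frac1X\sum_{n\le X}\Big(1+\frac{F(n)^2}{K^2}\Big)\ll1.$$
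The remaining primes contribute at most $\delta$, and the remaining higher prime powers contribute $O(1)$. Multiplying by $K'^2$ completes the proof.
\end{proof}

\section{Growth conditions and the proofs of the corollaries}

In this section the functions are fixed, and implied constants may depend on them. Let $c_j(x)$ be the numbers supplied by Theorem \ref{thm:sup}.

\begin{proof}[Proof of Corollary \ref{cor:growth}]
(a) Fix a prime $p\nmid a_j$, and apply Theorem \ref{thm:sup} to the largest power of $p$ not exceeding $x$. As $x\to\infty$, this gives
$$\frac{f_j(p)}{\log p}=c_j(x)+o(1).$$
So the left side has a value $c_j$ that does not depend on $p$. Since $L_j(n)$ is coprime to $a_j$, it follows that $F(n)=(\sum_jc_j)\log n+O(1)$. Hence $\sum_jc_j=0$.

(b) Theorem \ref{thm:sup} gives
\begin{equation}\label{eq:beta}
f_j(d)=c_j(x)\log d+O((\log x)^\beta)\qquad(d\le x,\ (d,a_j)=1).
\end{equation}
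For large $x$, take $d\in(x/2,x]$ coprime to $a_j$. Comparing \eqref{eq:beta} at two scales shows that
$$c_j(y)-c_j(x)\ll(\log x)^{\beta-1}\qquad(x\le y\le x^2).$$
If $\beta<1$, summing along $x,x^2,x^4,\dots$ gives $c_j(x)=c_j+O((\log x)^{\beta-1})$ for some constant $c_j$. If $\beta>1$, summing along $x,x^{1/2},x^{1/4},\dots$ gives $c_j(x)\ll(\log x)^{\beta-1}$.

If $\beta=1$, put $y=\log x$ and let $d$ be the product of the primes in $(y/2,y]$. For large $x$ we have $d\le x$, $(d,a_j)=1$ and $\log d\asymp\log x$. Applying \eqref{eq:beta} at scale $y$ to each of these primes yields $f_j(d)=(c_j(y)+O(1))\log d$. Comparison with \eqref{eq:beta} at scale $x$ gives $c_j(x)=c_j(\log x)+O(1)$, and so $c_j(x)\ll\log^*x$.

In all three cases the claim follows on taking $d=x=n$ in \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shifts}]
Necessity is Corollary \ref{cor:growth}(a) for the forms $n,n+1,\dots,n+k$. Conversely, if $\sum_jc_j=0$, then $\sum_jc_j\log(n+j)=O(1/n)$.
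\end{proof}

\end{document}
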